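\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem*{teoo}{Theorem}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}

\def\EOE{\hfill $\blacktriangle$}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\bh{\mathcal{B}(\mathcal{H})}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{\bf Normal subgroups of unitary groups\\ of von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
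\maketitle

\begin{abstract}
Let $\cM$ be a von Neumann algebra with center $\cZ$. In 1952 R.~V.~Kadison found the norm closed normal subgroups of the unitary group $\cU(\cM)$ when $\cM$ is a factor. Here we find all the normal subgroups, closed or not, for every $\cM$. They are the subgroups $N$ such that
$$
\big\langle e^{ix}:\ x=x^*\in[\cI,\cM]\big\rangle\ \subseteq\ N\ \subseteq\ \cU(\cZ)\cdot\big(\cU(\cM)\cap(1+\cI)\big)
$$
for some ideal $\cI$. The quotient of the two bounds is an abelian group, which we compute. The main tool is a Thompson-type exponential formula.\footnote{MSC[2020] Primary 46L10, 22E65; Secondary 46L05, 47L20.}
\end{abstract}

\tableofcontents

\section{Introduction}

The study of the normal subgroups of infinite dimensional unitary groups goes back to Kadison \cite{Kad}, who determined the norm closed ones for factors. Without the closure assumption the problem was taken up by P.~de la Harpe. He proved in \cite{H79} that $\cU(\cM)$ is simple modulo the scalars if $\cM$ is a factor of type II$_1$ or a countably decomposable factor of type III; quantitative versions were later obtained by Dowerk and Thom \cite{DT}. For a separable Hilbert space $\cH$, he showed in \cite{H76} that a proper non-central normal subgroup of $\cU(\cH)$ contains the finite rank perturbations of the identity with determinant one, and consists of compact perturbations of scalars. Many groups lie between these bounds, since every operator ideal produces one. To the best of our knowledge they have not been classified.

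More recently, Robert \cite{R} described the closed normal subgroups of the identity component of the unitary group of a C$^*$-algebra. Chand and Robert \cite{CR} proved that, for a simple unital C$^*$-algebra, the commutator subgroup of that component is simple modulo its center. Thus one either takes closures or has no proper ideals to deal with. In this paper we remove both restrictions for von Neumann algebras.

Two neighboring theories suggest the form of the answer. Normal subgroups of general linear groups are sandwiched between two groups attached to an ideal (Bass \cite{Bass}; see \cite{V,AV} for Banach algebras and operator ideals). Lie ideals of $\bh$ obey a similar law, by a theorem of Fong, Miers and Sourour \cite{FMS} that was extended in \cite{MM,BKS,Th}. However, the first theory is built on elementary matrices, which are not unitary. The usual passage from the second one to groups goes through the Trotter formula, and a limit does not distinguish one ideal of compact operators from another.

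Our way around this difficulty comes from the article \cite{ALV} by Antezana, Larotonda and Varela. Extending a theorem of R.~C.~Thompson \cite{T}, they write a product of exponentials of compact operators as the exponential of a sum of unitary conjugates. Such an identity involves no limit, so it is compatible with every ideal and with every normal subgroup. We use it in both directions, to turn questions about subgroups into questions about linear subspaces. We also follow \cite{ALV} in cutting the exponents with spectral projections, so that the multiples of $2\pi$ can be handled in a corner.

The paper is arranged as follows. Section \ref{pre} fixes the notation and collects the results that we quote. Section \ref{cstar} deals with a unital C$^*$-algebra having two complementary full projections, for instance $M_n(\cB)$ with $n\geq2$ and $\cB$ any unital C$^*$-algebra. We show that each normal subgroup $N$ of its unitary group determines a unique ideal $\cI$ with
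$$
E(\cI)\subseteq N\subseteq C(\cI)\,,
$$
where $E(\cI)$ is the lower bound displayed in the abstract and $C(\cI)$ consists of the unitaries that are central modulo $\cI$ (Theorem \ref{sandwich}).

In Section \ref{vn} we prove that, in a von Neumann algebra, the exponential induces an isomorphism
$$
\cI_h\big/\big([\cI,\cM]_h+2\pi\,\mathrm{span}_\Z\{\text{projections of }\cI\}\big)\ \cong\ \big(\cU(\cM)\cap(1+\cI)\big)\big/E(\cI)\,.
$$
This leads to our main result, the classification in Theorem \ref{main}. The Appendix reviews the commutator subspaces of operator ideals, and restates the answer for $\cU(\cH)$ in terms of eigenvalues.

\section{Preliminaries}\label{pre}

The letter $\cA$ denotes a unital C$^*$-algebra, $\cZ(\cA)$ its center and $\cU(\cA)$ its unitary group. The Hermitian part of a set $\cX\subseteq\cA$ is written $\cX_h$. The identity component $\cU_0(\cA)$ of $\cU(\cA)$ is generated by the elements $e^{ix}$, $x\in\cA_h$.

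We put $[x,y]=xy-yx$, and $[\cX,\cY]$ is the linear span of the commutators $[x,y]$ with $x\in\cX$, $y\in\cY$. For unitaries we put $(u,v)=uvu^*v^*$, and $(G,H)$ is the group generated by the elements $(u,v)$ with $u\in G$, $v\in H$. No closures are taken. In particular, an \emph{ideal} is a self-adjoint two-sided ideal, closed or not. In a von Neumann algebra, every two-sided ideal is self-adjoint.

For a projection $p$ we write $s_p=2p-1$. We shall often use that
\begin{equation}\label{cube}
[p,[p,[p,x]]]=[p,x]\qquad (x\in\cA).
\end{equation}
The projection $p$ is \emph{full} if it generates $\cA$ as an ideal. Equivalently, $1=\sum_k r_k^*pr_k$ for finitely many $r_k\in\cA$.

To an ideal $\cI$ we attach three normal subgroups of $\cU(\cA)$:
\begin{gather*}
E(\cI)=\big\langle e^{ix}:\ x\in[\cI,\cA]_h\big\rangle,\qquad \cU_\cI=\cU(\cA)\cap(1+\cI),\\
C(\cI)=\{u\in\cU(\cA):\ [u,\cA]\subseteq\cI\}.
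\end{gather*}
They satisfy $E(\cI)\subseteq\cU_\cI\subseteq C(\cI)$. Observe also that, if $x\in\cI$ and $v^*v=1$, then
\begin{equation}\label{conj}
vxv^*-x=[vx,v^*]\in[\cI,\cA].
\end{equation}

The formula that motivates our method reads as follows.

\begin{teoo}[Antezana, Larotonda and Varela \cite{ALV}]
For compact Hermitian operators $x,y$ on $\cH$, one can find an isometry $w$ and unitaries $u,v$ with
$$
e^{iwxw^*}e^{iwyw^*}=e^{i(uwxw^*u^*+vwyw^*v^*)}\,.
$$
\end{teoo}

The version that we need, valid in any $\cA$ for small exponents, is proved in Theorem \ref{local}.

\subsection{Some facts on von Neumann algebras}

Let $\cM$ be a von Neumann algebra. The Borel calculus of the principal argument $\Arg:\T\to(-\pi,\pi]$ shows that $\cU(\cM)=\cU_0(\cM)$. Since $\Arg\zeta/(\zeta-1)$ is bounded, it also shows that $\Arg u\in\cI$ when $u\in\cU_\cI$. Hence
\begin{equation}\label{onto}
\cU_\cI=\{e^{ix}:\ x\in\cI_h\}.
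\end{equation}
The projections of an ideal are closed under finite suprema, because $p\vee q-p\sim q-p\wedge q$.

Suppose that $\cM$ has no abelian direct summand. By maximality we can write $1=p+p'+r$, with $p\sim p'$ and $r$ an abelian projection. The central support of $p$ is then $1$, and so $r\precsim p$. It follows that \emph{both $p$ and $1-p$ are full}.

Two further results will be used.

\begin{teo}[Halpern \cite{Hal}; Fack and de la Harpe \cite{FH}]\label{fh}
If $\cM$ is properly infinite, then $[\cM,\cM]=\cM$. If $\cM$ is finite, then $[\cM,\cM]$ is the kernel of the center-valued trace. In particular, $\cM=\cZ(\cM)+[\cM,\cM]$ for every $\cM$.
\end{teo}

\begin{teo}[Ber and Sukochev \cite{BS}]\label{bs}
If $\cI$ is an ideal of $\cM$ and $a\in\cM$ satisfies $[a,\cM]\subseteq\cI$, then $a\in\cZ(\cM)+\cI$.
\end{teo}

\section{Normal subgroups for C$^*$-algebras with two full projections}\label{cstar}

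The next theorem is known in substance. It is the integrated form of the first Kashiwara--Vergne equation, which is due to Rouvi\`ere \cite{Rou}; that equation was brought to the study of commutators in C$^*$-algebras by Ng and Robert \cite{NR}. We give a proof, since we need both identities.

\begin{teo}\label{local}
Let $\cA$ be a unital C$^*$-algebra, and let $x_1,\dots,x_m\in\cA_h$ satisfy $\sum_j\|x_j\|\leq1/20$. There exist $u_j,v_j\in\cU_0(\cA)$ such that
\begin{align}
e^{ix_1}\cdots e^{ix_m}&=e^{i(u_1x_1u_1^*+\dots+u_mx_mu_m^*)}\,,\label{T1}\\
e^{i(x_1+\dots+x_m)}&=(v_1e^{ix_1}v_1^*)\cdots(v_me^{ix_m}v_m^*)\,.\label{T2}
\end{align}
\end{teo}

\begin{proof}
By induction, it suffices to take $m=2$. Consider $t\in[0,1]$ and skew-Hermitian $X,Y$ with $\|X\|+\|Y\|<1/10$. Put $\phi(\zeta)=(e^\zeta-1)/\zeta$, and write
$$
\frac{\zeta\log\zeta}{\zeta-1}=1+(\zeta-1)\psi(\zeta),
$$
with $\psi$ analytic for $|\zeta-1|<1$. The integral form of the Baker--Campbell--Hausdorff formula gives $e^{tX}e^{tY}=e^{tZ}$, where
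$$
Z=X+Y+\int_0^1(R_s-1)\psi(R_s)Y\,ds\,,\qquad R_s=e^{t\ad X}e^{st\ad Y}.
$$
Since $R_s-1=(e^{t\ad X}-1)e^{st\ad Y}+(e^{st\ad Y}-1)$, we obtain
$$
Z=X+Y+t[X,F]+t[Y,G]
$$
with
$$
F=\int_0^1\phi(t\ad X)e^{st\ad Y}\psi(R_s)Y\,ds\,,\qquad G=\int_0^1s\,\phi(st\ad Y)\psi(R_s)Y\,ds\,.
$$
Define
$$
a=Z-\phi(-t\ad X)^{-1}F\,,\qquad b=-\phi(t\ad Y)^{-1}G\,.
$$
These are skew-Hermitian, and they are bounded Lipschitz functions of $(t,X,Y)$. With $P=e^{t\ad X}$ and $Q=e^{t\ad Y}$, they satisfy
\begin{equation}\label{kv}
X+Y+(P^{-1}-1)a+(1-Q)b=P^{-1}Z\,.
\end{equation}

Consider the differential equation $\dot X=[a,X]$, $\dot Y=[b,Y]$. Along a solution, $X$ and $Y$ are conjugated by the unitary solutions of $\dot u=au$ and $\dot v=bv$. Thus their norms are constant, and the solution exists on all of $[0,1]$, whatever the initial time. For $g=e^{tX}e^{tY}$, differentiation shows that $e^{-tX}\dot g\,e^{-tY}$ is the left hand side of \eqref{kv}. Therefore $\dot g=Zg$. On the other hand, $g=e^{tZ}$ gives
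$$
\dot g=Zg+t\,D\exp_{tZ}(\dot Z),
$$
and $D\exp_{tZ}$ is invertible. So $Z$ is constant along the solution, that is,
$$
e^{X(1)}e^{Y(1)}=e^{X(0)+Y(0)}.
$$
Prescribing the value $(ix_1,ix_2)$ at $t=1$ yields \eqref{T1}, and prescribing it at $t=0$ yields \eqref{T2}.
\end{proof}

\begin{cor}\label{lie}
If a subgroup $N\subseteq\cU(\cA)$ is normalized by $\cU_0(\cA)$, then
$$
L(N)=\{x\in\cA_h:\ e^{itx}\in N\ \text{ for all }t\in\R\}
$$
is a real linear space, invariant under conjugation by $\cU_0(\cA)$.
\end{cor}

\begin{proof}
Only additivity needs an argument. For $x,y\in L(N)$ and small $t$, formula \eqref{T2} shows that $e^{it(x+y)}\in N$. Taking powers we reach every $t$.
\end{proof}

We can now state the main result of this section.

\begin{teo}\label{sandwich}
Suppose that $\cA$ contains full projections $p_1,p_2$ with $p_1+p_2=1$.
\begin{enumerate}
\item If a subgroup $N\subseteq\cU(\cA)$ is normalized by $\cU_0(\cA)$, there is a unique ideal $\cI$ such that
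\begin{equation}\label{sand}
E(\cI)\subseteq N\subseteq C(\cI)\,.
\end{equation}
Moreover, $E(\cI)\subseteq(\cU_0(\cA),N)$.
\item If in addition $\cA=\cZ(\cA)+[\cA,\cA]$, then every subgroup $N$ satisfying \eqref{sand} is normalized by $\cU_0(\cA)$, and $(\cU_0(\cA),N)=E(\cI)$.
\end{enumerate}
\end{teo}

\begin{rem}
The first item applies to $M_n(\cB)$ for $n\geq2$ and any unital C$^*$-algebra $\cB$, and to every properly infinite unital C$^*$-algebra. By Section \ref{pre}, both items apply to von Neumann algebras without abelian direct summand. We make no claim about algebras lacking the projections $p_1,p_2$. \EOE
\end{rem}

The plan of the proof is the following. Given $u\in N$ and a projection $p$, the commutator $(u,e^{itp})$ belongs to $N$ and to the algebra generated by the two projections $p$ and $upu^*$. In that algebra we can compute explicitly, and we find whole one-parameter groups inside $N$. So the space $L(N)$ is large enough to detect the failure of $u$ to be central. It remains to compare $L(N)$ with an ideal, which is a linear problem. These steps are carried out in three lemmas.

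Given projections $p$ and $q$, we put $c=q-p$ and $h=p+q-1$. Then
\begin{equation}\label{cliff}
s_q=h+c,\qquad s_p=h-c,\qquad hc=-ch=[p,q],\qquad h^2+c^2=1,
\end{equation}
and both $c^2$ and $h^2$ commute with $p$ and $q$.

\begin{lem}\label{two}
Let $\tau\in\cA_h$ commute with $p$ and $q$, and let $\|\tau\|<\pi/2$. Then
\begin{equation}\label{prod}
e^{i\tau s_q}e^{-i\tau s_p}=1-2c^2\sin^2\tau+2i\sin\tau\,(\cos\tau+ih\sin\tau)\,c\,.
\end{equation}
This element is conjugate, by an element of $\cU_0(\cA)$, to $e^{2i\arcsin(c\sin\tau)}$.
\end{lem}

\begin{proof}
The identity follows by expanding
$$
\big(\cos\tau+i(h+c)\sin\tau\big)\big(\cos\tau-i(h-c)\sin\tau\big)
$$
with the help of \eqref{cliff}. Put $\rho=(1-c^2\sin^2\tau)^{1/2}$ and $\alpha=\arctan(h\tan\tau)$, so that $\cos\tau+ih\sin\tau=\rho e^{i\alpha}$. The element $\alpha$ anticommutes with $c$, and it commutes with $c^2$ and $\tau$. Hence $\omega=e^{i\alpha/2}$ satisfies $\omega c\omega^*=e^{i\alpha}c$. The right hand side of \eqref{prod} is therefore equal to
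$$
\omega\,(\rho+ic\sin\tau)^2\,\omega^*=\omega\,e^{2i\arcsin(c\sin\tau)}\,\omega^*.\qedhere
$$
\end{proof}

\begin{lem}\label{extract}
Let $N\subseteq\cU(\cA)$ be a subgroup normalized by $\cU_0(\cA)$. If $u\in N$, $p$ is a projection and $q=upu^*$, then $[q,[q,p]]\in L(N)$.
\end{lem}

\begin{proof}
Since $s_p\in\cU_0(\cA)$, the element $g=(u,s_p)=s_qs_p$ belongs to $N$. Put $q'=gpg^*=s_qps_q$ and $c'=q'-p$. Then
$$
c'=-2[q,[q,p]]\,,\qquad c'^{\,2}=-4[p,q]^2=4h^2c^2.
$$
In particular, $c'^{\,2}$ commutes with $p$ and $q$, and so with $g$ and $q'$.

Fix $t\in(-1,1)$ and let $\tau=f(c')$, where $f(\xi)=\arcsin(\sin(t\xi)/\xi)$. The function $f$ is even and continuous, with $|f|\leq\arcsin|t|<\pi/2$. Thus $\tau$ is a function of $c'^{\,2}$, and it commutes with $p$, $q'$ and $g$. Consequently
$$
e^{i\tau s_{q'}}e^{-i\tau s_p}=(g,e^{i\tau s_p})\in N.
$$
By Lemma \ref{two}, applied to $p$ and $q'$, this element is $\cU_0(\cA)$-conjugate to
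$$
e^{2i\arcsin(c'\sin\tau)}=e^{2i\arcsin(\sin tc')}=e^{2itc'}.
$$
Hence $e^{2itc'}\in N$ for $|t|<1$, and $c'\in L(N)$.
\end{proof}

The third lemma is of the kind familiar from the theory of Lie ideals, and its proof uses the Peirce decomposition in the manner of \cite{FMS,MM,BKS,Th}.

\begin{lem}\label{linear}
Let $p_1,p_2$ be full projections with $p_1+p_2=1$. Let $L\subseteq\cA_h$ be a real subspace invariant under conjugation by $\cU_0(\cA)$, and put $\cL=L+iL$. Then the ideal $\cI$ generated by $p_1\cL p_2$ satisfies
$$
[\cI,\cA]\subseteq\cL\qquad\text{and}\qquad[\cL,\cA]\subseteq\cI.
$$
Moreover, the linear span $\cP$ of the projections of $\cA$ contains $[\cA,\cA]$ and generates $\cA$ as an algebra.
\end{lem}

\begin{proof}
Write $\cA_{jk}=p_j\cA p_k$, $\cX=p_1\cL p_2$ and $\cY=p_2\cL p_1=\cX^*$. Since $p_1$ is full, there are finitely many $b_k\in\cA_{12}$ with $p_2=\sum_kb_k^*b_k$. The same holds with the indices exchanged. In particular, $\cA_{12}+\cA_{21}$ generates $\cA$ as an algebra.

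If $w\in\cA_{12}+\cA_{21}$ is a Hermitian contraction, it anticommutes with $s_{p_1}$. Then $s_{p_1}(1-w^2)^{1/2}\pm w$ are symmetries, so $w$ is a difference of two projections. Thus $\cA_{12}+\cA_{21}\subseteq\cP$, and $\cP$ generates $\cA$.

For a projection $p$ and $x\in\cL$, the trigonometric polynomial $e^{itp}xe^{-itp}$ takes values in $\cL$. So its coefficients $px(1-p)$ and $(1-p)xp$ lie in $\cL$. This proves that
\begin{equation}\label{inv}
\cX+\cY\subseteq\cL\qquad\text{and}\qquad[\cA_{12}+\cA_{21},\cL]\subseteq[\cP,\cL]\subseteq\cL.
\end{equation}
Conjugating by $v_1+v_2$, with $v_j\in\cU_0(\cA_{jj})$, we see that $v_1\cX v_2^*\subseteq\cX$. Since $\cU_0(\cA_{jj})$ spans $\cA_{jj}$, we get
$$
\cA_{11}\cX\cA_{22}\subseteq\cX\qquad\text{and}\qquad\cA_{22}\cY\cA_{11}\subseteq\cY.
$$

\medskip
\noindent\textbf{Claim:} $\cA_{12}\cY\cA_{12}\subseteq\cX$.

\medskip
For $y\in\cY$ and $a,b\in\cA_{12}$, let $T_y(a,b)$ be the class of $ayb$ in $\cA_{12}/\cX$. By \eqref{inv},
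$$
ayb+bya=-[a,[b,y]]\in\cL\cap\cA_{12}=\cX,
$$
so $T_y$ is antisymmetric. For $d\in\cA_{22}$ we deduce that
$$
T_y(ad,b)=T_{dy}(a,b)=-T_{dy}(b,a)=-T_y(bd,a)=T_y(a,bd).
$$
In the same way, $T_y(da,b)=T_y(a,db)$ for $d\in\cA_{11}$. Put $m=\sum_kb_kb_k^*$. These two rules give
\begin{align*}
T_y(a,b)&=\sum_kT_y\big((ab_k^*)b_k,\,b\big)=\sum_kT_y\big(b_k,\,a(b_k^*b)\big)\\
&=\sum_kT_y(b_kb_k^*b,\,a)=-T_y(a,mb).
\end{align*}
Hence $T_y(a,(p_1+m)b)=0$ for all $a,b$. As $p_1+m$ is invertible in $\cA_{11}$, we have $T_y=0$, and the claim is proved.

\medskip
It follows that $p_1\cI p_2=\cX$ and $p_2\cI p_1=\cY$. By fullness, $p_1\cI p_1$ is spanned by $\cX\cA_{21}$, and $p_2\cI p_2$ is spanned by $\cY\cA_{12}$. Splitting into corners, $[\cI,\cA]$ is contained in the sum of
$$
\cX+\cY,\quad[\cX,\cA_{21}],\quad[\cY,\cA_{12}],\quad[p_1\cI p_1,\cA_{11}],\quad[p_2\cI p_2,\cA_{22}].
$$
The first three spaces lie in $\cL$ by \eqref{inv}. The fourth is contained in the second, since
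$$
[xb,d]=[x,bd]-[dx,b]\qquad(x\in\cX,\ b\in\cA_{21},\ d\in\cA_{11}).
$$
Likewise, the fifth is contained in the third. Thus $[\cI,\cA]\subseteq\cL$.

Now let $x\in\cL$. Its off-diagonal part belongs to $\cX+\cY\subseteq\cI\cap\cL$, so its diagonal part $x_0$ belongs to $\cL$. For $a\in\cA_{12}$ we have $[x_0,a]\in\cL\cap\cA_{12}=\cX$, and for $a\in\cA_{21}$ we have $[x_0,a]\in\cY$. So $x$ commutes modulo $\cI$ with a set that generates $\cA$. This shows that $[\cL,\cA]\subseteq\cI$.

Finally, take for $L$ the real span of the projections. Then $\cX=\cA_{12}$ and $\cI=\cA$, so that $[\cA,\cA]\subseteq\cP$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sandwich}]
(1) By Corollary \ref{lie}, Lemma \ref{linear} applies to $L=L(N)$. Let $\cI$ be the resulting ideal. The inclusion $[\cI,\cA]_h\subseteq L(N)$ says that $E(\cI)\subseteq N$.

Let $u\in N$, let $p$ be a projection, and define $c$ and $h$ from $p$ and $q=upu^*$. Since the projections generate $\cA$ and $c=[u,p]u^*$, the inclusion $N\subseteq C(\cI)$ will follow once we prove that $c\in\cI$. By \eqref{cube} and Lemmas \ref{extract} and \ref{linear},
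\begin{equation}\label{hc}
hc=-[q,[q,[q,p]]]\in[\cA,L(N)]\subseteq\cI.
\end{equation}
If $\|u-1\|<1/2$, then $\|c\|<1$, so $h$ is invertible and $c\in\cI$. Hence every element of $N$ at distance less than $1/2$ from $1$ belongs to $C(\cI)$.

For a general $u\in N$, apply this fact to $g=(u,e^{i\tau s_p})=e^{i\tau s_q}e^{-i\tau s_p}$, with $\tau>0$ a small scalar. By \eqref{prod} and \eqref{hc},
$$
g-g^*\equiv4i\sin\tau\cos\tau\;c\pmod\cI.
$$
So $c$ is central modulo $\cI$. Then $upu^*=p+c$ and $u^*pu\equiv p-c$ are both idempotent modulo $\cI$. Subtracting the two idempotency relations we get $4pc\equiv2c$, that is, $s_pc\in\cI$. Therefore $c\in\cI$, and \eqref{sand} holds.

For the uniqueness, let $x\in p_1\cI p_2$ and $y=x+x^*$. Since $x=[p_1,x]$, we have $e^{ity}\in E(\cI)$ for every real $t$. Suppose that all these exponentials belong to $C(\cJ)$ for some ideal $\cJ$. As $y$ anticommutes with $s_{p_1}$,
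$$
2i\sin(ty)=e^{ity}-s_{p_1}e^{ity}s_{p_1}\in\cJ.
$$
For small $t\neq0$, $\sin(ty)$ is the product of $y$ and an invertible element. So $y\in\cJ$, and $x\in\cJ$. By fullness $p_1\cI p_2$ generates $\cI$, and hence $\cI\subseteq\cJ$. In particular, $E(\cI)\subseteq C(\cJ)$ implies $\cI\subseteq\cJ$, which gives the uniqueness.

The group $N'=(\cU_0(\cA),N)$ is normalized by $\cU_0(\cA)$, so it satisfies \eqref{sand} for some ideal $\cJ$. It contains all the elements $e^{2ity}=(e^{ity},s_{p_1})$. By the last paragraph $\cI\subseteq\cJ$, and so $E(\cI)\subseteq E(\cJ)\subseteq N'$.

\medskip
(2) In view of (1), it is enough to prove that $(\cU_0(\cA),C(\cI))\subseteq E(\cI)$. By the hypothesis and Lemma \ref{linear}, $\cA=\cZ(\cA)+\cP$. Let $K$ be the normal subgroup generated by the elements $e^{itp}$, where $p$ is a projection, and $e^{iz}$, where $z\in\cZ(\cA)_h$. By Corollary \ref{lie} we have $L(K)=\cA_h$, so $K=\cU_0(\cA)$. It therefore suffices to show that
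$$
(u,e^{i\tau s_p})\in E(\cI)
$$
for $u\in C(\cI)$, $p$ a projection, and $\tau$ a scalar with $|\tau|<\pi/2$. By Lemma \ref{two}, this will follow if $\arcsin(c\sin\tau)\in[\cI,\cA]$, where $c$ and $h$ are defined from $p$ and $upu^*$ as before.

For every projection $r$, identity \eqref{cube} shows that $[u,r]\in[\cI,\cA]$. Since $\cA=\cZ(\cA)+\cP$, we get $[u,\cA]\subseteq[\cI,\cA]$. In particular $c=[u,pu^*]\in[\cI,\cA]$. The function $\arcsin(\xi\sin\tau)-\tau\xi$ is odd, analytic near $[-1,1]$, and zero at $\pm1$. So it equals $\xi(1-\xi^2)\kappa(\xi^2)$ for some continuous function $\kappa$. Using \eqref{cliff},
$$
\arcsin(c\sin\tau)=\tau c+h^2c\,\kappa(c^2)=\tau c+\tfrac12\big[h,\,hc\,\kappa(c^2)\big]\in[\cI,\cA].\qedhere
$$
\end{proof}

\section{Normal subgroups for von Neumann algebras}\label{vn}

From now on $\cM$ is a von Neumann algebra with center $\cZ$. For an ideal $\cI$ of $\cM$, consider the additive group
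$$
\Lambda_\cI=[\cI,\cM]_h+2\pi\,\mathrm{span}_\Z\{p\in\cI:\ p\text{ is a projection}\}\subseteq\cI_h\,.
$$
Our next goal is to compute $\cU_\cI/E(\cI)$. The answer is an algebraic counterpart, for ideals that need not be closed, of the determinant of de la Harpe and Skandalis \cite{HS}. Two lemmas prepare the way.

\begin{lem}\label{corner}
Let $\cN$ be a von Neumann algebra. If $y_1,\dots,y_m\in\cN_h$ and $e^{iy_1}\cdots e^{iy_m}=1$, then $y_1+\dots+y_m\in\Lambda_\cN$.
\end{lem}

\begin{proof}
By Theorem \ref{fh} we may discard the properly infinite summand. So assume that $\cN$ is finite, with center-valued trace $T$, and put $z=T(\sum_jy_j)/2\pi$. The summand of type I$_n$ has the form $M_n(C(\Omega_n))$. Taking determinants pointwise, we see that $nz$ is integer valued on $\Omega_n$.

Choose an integer $k\geq\|z\|$, and write
$$
z+k=\sum_{l=0}^{2k-1}z_l\,,\qquad z_l=\min\{1,(z+k-l)_+\}.
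$$
Each $z_l$ is a central positive contraction, with values in $\frac1n\Z$ on $\Omega_n$. On a summand of type II$_1$, every central positive contraction is the trace of a projection. Thus $z_l=T(r_l)$ for some projection $r_l\in\cN$. The element $\sum_jy_j-2\pi(\sum_lr_l-k)$ has trace zero, and by Theorem \ref{fh} it lies in $[\cN,\cN]$.
\end{proof}

\begin{lem}\label{periods}
If $x_1,\dots,x_m\in\cI_h$ and $e^{ix_1}\cdots e^{ix_m}=1$, then $x_1+\dots+x_m\in\Lambda_\cI$.
\end{lem}

\begin{proof}
Let $r_j$ be the spectral projection of $x_j$ for the set $\{|t|>1/(20m)\}$. It is the product of $x_j$ and a bounded Borel function of $x_j$, so $r_j\in\cI$. Put
$$
x_j'=x_j(1-r_j),\qquad w_j=e^{ix_1'}\cdots e^{ix_{j-1}'},\qquad y_j=w_jx_jr_jw_j^*\,,
$$
with $w_1=1$. Since $e^{ix_j}=e^{ix_jr_j}e^{ix_j'}$, the hypothesis becomes
$$
e^{iy_1}\cdots e^{iy_m}\cdot e^{ix_1'}\cdots e^{ix_m'}=1.
$$
By \eqref{T1}, the product of the last $m$ factors equals $e^{iy}$, where $y=\sum_ju_jx_j'u_j^*$ for some unitaries $u_j$. Note that $\|y\|\leq1/20$.

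The projection $q=\bigvee_jw_jr_jw_j^*$ belongs to $\cI$, and all the $y_j$ lie in the corner $\cN=q\cM q\subseteq\cI$. Hence $e^{iy}\in\cN+(1-q)$, and $y=\Arg e^{iy}$ lies in $\cN$ as well. Lemma \ref{corner}, applied in $\cN$, gives
$$
y_1+\dots+y_m+y\in\Lambda_\cN\subseteq\Lambda_\cI.
$$
By \eqref{conj}, this sum differs from $x_1+\dots+x_m$ by an element of $[\cI,\cM]_h$.
\end{proof}

\begin{teo}\label{det}
For every ideal $\cI$ of $\cM$, the map $x\mapsto e^{ix}$ induces a group isomorphism
$$
\cI_h/\Lambda_\cI\ \cong\ \cU_\cI/E(\cI).
$$
\end{teo}

\begin{proof}
Let $v\in\cU(\cM)$, and let $x\in\cI_h$ have small norm. By \eqref{T1},
$$
(v,e^{ix})=e^{ivxv^*}e^{-ix}=e^{iz},
$$
where $z$ is a difference of two unitary conjugates of $x$. So $z\in[\cI,\cM]_h$ by \eqref{conj}. By \eqref{onto} the elements $e^{ix}$ of this kind generate $\cU_\cI$. Hence $\cU_\cI/E(\cI)$ is central in $\cU(\cM)/E(\cI)$.

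Given $x,y\in\cI_h$ and a large integer $k$, formula \eqref{T2} now shows that $e^{i(x+y)/k}$ and $e^{ix/k}e^{iy/k}$ agree modulo $E(\cI)$. Taking $k$-th powers in the abelian group $\cU_\cI/E(\cI)$, we find that $x\mapsto e^{ix}E(\cI)$ is a homomorphism on $\cI_h$. It is onto by \eqref{onto}, and it vanishes on the generators of $\Lambda_\cI$.

Conversely, suppose that $x\in\cI_h$ and $e^{ix}\in E(\cI)$. Then $e^{-ix}e^{iy_1}\cdots e^{iy_m}=1$ for some $y_j\in[\cI,\cM]_h$, and Lemma \ref{periods} gives $x\in\Lambda_\cI$.
\end{proof}

Let $z_0$ be the central projection for which $\cM(1-z_0)$ is the largest abelian direct summand of $\cM$.

\begin{teo}\label{main}
A subgroup $N$ of $\cU(\cM)$ is normal if and only if there is an ideal $\cI\subseteq\cM z_0$ such that
$$
E(\cI)\subseteq N\subseteq\cU(\cZ)\,\cU_\cI\,.
$$
This ideal is unique, and $(\cU(\cM),N)=E(\cI)$. The map $(w,x)\mapsto we^{ix}$ identifies $\cU(\cZ)\,\cU_\cI/E(\cI)$ with the abelian group
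$$
K_\cI=\big(\cU(\cZ)\times\cI_h/\Lambda_\cI\big)\big/\big\{(e^{ix},-x+\Lambda_\cI):\ x\in\cZ_h\cap\cI\big\}.
$$
Thus the normal subgroups of $\cU(\cM)$ correspond bijectively to the pairs formed by an ideal $\cI\subseteq\cM z_0$ and a subgroup of $K_\cI$.
\end{teo}

\begin{proof}
We first check that $C(\cI)=\cU(\cZ)\,\cU_\cI$. The inclusion $\supseteq$ is clear. If $u\in C(\cI)$, Theorem \ref{bs} provides $a\in\cZ$ with $u-a\in\cI$. Then $a^*a-1\in\cI$, and so
$$
|a|-1=(a^*a-1)(1+|a|)^{-1}\in\cI.
$$
Writing $a=w|a|$ with $w\in\cU(\cZ)$, we get $w^*u\in\cU_\cI$.

If $z_0=1$, both hypotheses of Theorem \ref{sandwich} hold by Section \ref{pre}. Since $\cU_0(\cM)=\cU(\cM)$, that theorem gives the characterization of the normal subgroups, the uniqueness of $\cI$ and the formula for $(\cU(\cM),N)$.

In general, $\cU(\cM)$ is the direct product of the central subgroup $\cU(\cM(1-z_0))$ and $\cU(\cM z_0)$, and we may assume that $z_0\neq0$. If $N$ is normal, then $Nz_0$ is normal in $\cU(\cM z_0)$. Let $\cI\subseteq\cM z_0$ be its ideal. Group commutators do not depend on the central factor, so $(\cU(\cM),N)=E(\cI)$, and this group is contained in $N$. Also $N\subseteq C(\cI)$. Conversely, $(\cU(\cM),C(\cI))=E(\cI)$, so every group between $E(\cI)$ and $C(\cI)$ is normal. The uniqueness follows on multiplying by $z_0$.

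By Theorem \ref{det}, the map $(w,x+\Lambda_\cI)\mapsto we^{ix}E(\cI)$ is a well defined homomorphism onto $\cU(\cZ)\,\cU_\cI/E(\cI)$. Suppose that $we^{iy}\in E(\cI)$, with $w\in\cU(\cZ)$ and $y\in\cI_h$. Then $w\in\cU_\cI$, so $w=e^{ix}$ with $x=\Arg w\in\cZ_h\cap\cI$. Theorem \ref{det} gives $x+y\in\Lambda_\cI$. Hence the kernel is the subgroup appearing in the definition of $K_\cI$.
\end{proof}

\begin{rem}\label{factors}
Let $\cM$ be an infinite dimensional factor. If $\cI$ is a proper ideal, then $K_\cI=\T\times\cI_h/\Lambda_\cI$. For $\cI=\cM$, Theorem \ref{fh} gives $\Lambda_\cM=\cM_h$, and so $E(\cM)=\cU(\cM)$. When $0$ and $\cM$ are the only ideals, we recover the simplicity theorem of \cite{H79}. For factors of types I$_\infty$ and II$_\infty$, Theorem \ref{main} describes the normal subgroups arising from the remaining ideals. \EOE
\end{rem}

\appendix

\section{A short review of commutators in operator ideals}

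Let $\cH$ be separable and infinite dimensional. The proper ideals of $\bh$ consist of compact operators, and the non-zero ones contain all finite rank operators. It might be expected that $[\cI,\bh]$ is either $\cI$ or the kernel of the usual trace, but G.~Weiss \cite{W} showed that this fails for the trace class. The general description was found by Dykema, Figiel, Weiss and Wodzicki. For a compact Hermitian $x$, list the eigenvalues $\lambda_n(x)$ with multiplicity and by non-increasing modulus, adding zeros if $x$ has finite rank. Put
$$
m(x)=\diag\Big(\frac{\lambda_1(x)+\dots+\lambda_n(x)}{n}\Big)_{n\geq1}.
$$

\begin{teo}[\cite{DFWW}]\label{dfww}
Let $\cI$ be a proper ideal of $\bh$ and let $x\in\cI_h$. Then $x\in[\cI,\bh]$ if and only if $m(x)\in\cI$.
\end{teo}

Together with Section \ref{vn}, this makes the normal structure of $\cU(\cH)$ explicit. In the next statement, $2\pi k$ is regarded as an operator on a one-dimensional space.

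\begin{cor}
\begin{enumerate}
\item The proper normal subgroups of $\cU(\cH)$ correspond bijectively to the pairs formed by a proper ideal $\cI$ and a subgroup of $\T\times\cI_h/\Lambda_\cI$.
\item If $\cI$ is a proper non-zero ideal and $x\in\cI_h$, then $e^{ix}\in E(\cI)$ if and only if $m(x\oplus2\pi k)\in\cI$ for some $k\in\Z$.
\item Let $x\neq0$ and $y$ be compact Hermitian operators of norm at most $\pi$, and let $\cI$ be the ideal generated by $x$. Then $e^{iy}$ is a finite product of unitary conjugates of $e^{ix}$ and $e^{-ix}$ if and only if $y\in\cI$ and
$$
m(y\oplus jx\oplus2\pi k)\in\cI\qquad\text{for some }j,k\in\Z.
$$
\end{enumerate}
\end{cor}

\begin{proof}
The first item is Theorem \ref{main} with Remark \ref{factors}.

The projections of a proper non-zero ideal are those of finite rank. By \eqref{conj} we have $\Lambda_\cI=[\cI,\bh]_h+2\pi\Z r$ for any rank one projection $r$, and sums agree with direct sums modulo $[\cI,\bh]$. So the second item follows from Theorems \ref{det} and \ref{dfww}.

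For the third, note that $\langle e^{ix}\rangle E(\cI)$ is normal by Theorem \ref{main}. Any normal subgroup containing $e^{ix}$ lies between $E(\cJ)$ and $\T\,\cU_\cJ$ for some ideal $\cJ$. Since $e^{ix}-1$ is compact and $\|x\|\leq\pi$, this forces $x\in\cJ$, and so $E(\cI)\subseteq E(\cJ)$. Thus $\langle e^{ix}\rangle E(\cI)$ is the normal closure of $e^{ix}$. It contains $e^{iy}$ exactly when $y\in\cI$ and $y+jx\in\Lambda_\cI$ for some $j\in\Z$. Theorem \ref{dfww} finishes the proof.
\end{proof}

For the finite rank operators, $E(\cI)$ is the group of unitaries of determinant one, which is the lower bound found in \cite{H76}. For the compact operators, and for the Schatten classes with $1<p<\infty$ (by Hardy's inequality), $E(\cI)=\cU_\cI$. The only normal subgroups attached to these ideals are then the products of $\cU_\cI$ with groups of scalars.

For the trace class, $E(\cI)$ is strictly smaller than the kernel of the Fredholm determinant. Indeed, let $a_n=1/(n\log^2(n+1))$, and let $x$ have eigenvalues $-\sum_na_n,\,a_1,\,a_2,\dots$ Then $\det e^{ix}=1$. However, the entries of $m(x\oplus2\pi k)$ have size $1/(n\log n)$ if $k=0$ and $1/n$ otherwise, so they are never summable.

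\begin{thebibliography}{99}
\small

\bibitem{AV} J. Anderson, L. N. Vaserstein, Commutators in ideals of trace class operators, Indiana Univ. Math. J. 35 (1986), 345--372.

\bibitem{ALV} J. Antezana, G. Larotonda, A. Varela, Thompson-type formulae, J. Funct. Anal. 262 (2012), 1515--1528; arXiv:1107.0348.

\bibitem{Bass} H. Bass, $K$-theory and stable algebra, Publ. Math. IH\'ES 22 (1964), 5--60.

\bibitem{BS} A. F. Ber, F. A. Sukochev, Commutator estimates in W$^*$-algebras, J. Funct. Anal. 262 (2012), 537--568.

\bibitem{BKS} M. Bre\v{s}ar, E. Kissin, V. S. Shulman, Lie ideals: from pure algebra to C$^*$-algebras, J. Reine Angew. Math. 623 (2008), 73--121.

\bibitem{CR} A. Chand, L. Robert, Simplicity, bounded normal generation, and automatic continuity of groups of unitaries, Adv. Math. 415 (2023), 108894.

\bibitem{DT} P. A. Dowerk, A. Thom, Bounded normal generation and invariant automatic continuity, Adv. Math. 346 (2019), 124--169.

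\bibitem{DFWW} K. Dykema, T. Figiel, G. Weiss, M. Wodzicki, Commutator structure of operator ideals, Adv. Math. 185 (2004), 1--79.

\bibitem{FH} T. Fack, P. de la Harpe, Sommes de commutateurs dans les alg\`ebres de von Neumann finies continues, Ann. Inst. Fourier 30 (1980), 49--73.

\bibitem{FMS} C. K. Fong, C. R. Miers, A. R. Sourour, Lie and Jordan ideals of operators on Hilbert space, Proc. Amer. Math. Soc. 84 (1982), 516--520.

\bibitem{Hal} H. Halpern, Commutators in properly infinite von Neumann algebras, Trans. Amer. Math. Soc. 139 (1969), 55--73.

\bibitem{H76} P. de la Harpe, Sous-groupes distingu\'es du groupe unitaire et du groupe g\'en\'eral lin\'eaire d'un espace de Hilbert, Comment. Math. Helv. 51 (1976), 241--257.

\bibitem{H79} P. de la Harpe, Simplicity of the projective unitary groups defined by simple factors, Comment. Math. Helv. 54 (1979), 334--345.

\bibitem{HS} P. de la Harpe, G. Skandalis, D\'eterminant associ\'e \`a une trace sur une alg\`ebre de Banach, Ann. Inst. Fourier 34 (1984), 241--260.

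\bibitem{Kad} R. V. Kadison, Infinite unitary groups, Trans. Amer. Math. Soc. 72 (1952), 386--399.

\bibitem{MM} L. W. Marcoux, G. J. Murphy, Unitarily-invariant linear spaces in C$^*$-algebras, Proc. Amer. Math. Soc. 126 (1998), 3597--3605.

\bibitem{NR} P. W. Ng, L. Robert, The kernel of the determinant map on pure C$^*$-algebras, Houston J. Math. 43 (2017), 139--168.

\bibitem{R} L. Robert, Normal subgroups of invertibles and of unitaries in a C$^*$-algebra, J. Reine Angew. Math. 756 (2019), 285--319.

\bibitem{Rou} F. Rouvi\`ere, Espaces sym\'etriques et m\'ethode de Kashiwara--Vergne, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 553--581.

\bibitem{Th} H. Thiel, Lie ideals in properly infinite C$^*$-algebras, preprint (2024).

\bibitem{T} R. C. Thompson, Proof of a conjectured exponential formula, Linear and Multilinear Algebra 19 (1986), 187--197.

\bibitem{V} L. N. Vaserstein, Normal subgroups of the general linear groups over Banach algebras, J. Pure Appl. Algebra 41 (1986), 99--112.

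\bibitem{W} G. Weiss, Commutators of Hilbert--Schmidt operators II, Integral Equations Operator Theory 3 (1980), 574--600.

\end{thebibliography}

\end{document}
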